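\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{ex}[lemma]{Example}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pe}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\dRB}{\mathrm{dRB}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Fh}{\mathcal{F}}
\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Rh}{\mathcal{R}}
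\newcommand{\Vh}{\mathcal{V}}
\newcommand{\Yh}{\mathcal{Y}}

\begin{document}
\title[The period conjecture in a pencil]{Kontsevich's period conjecture for all but finitely many integral members of a pencil}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_0,f_1$ span a Lefschetz pencil of hypersurfaces over $\Q$ with infinite monodromy, and let $f_0$ be smooth. We prove Kontsevich's period conjecture for the primitive motive of $qf_0+f_1=0$ for all but finitely many integers $q$. This comes from a finiteness theorem for period relations of bounded degree in arbitrary one-parameter families of mixed motives. A second consequence is the de Rham--Betti conjecture over $\Q$ for all powers of all but finitely many of these hypersurfaces in odd dimension. The Diophantine input is proved in two appendices.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

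Integrating the algebraic de Rham classes of a pair $(X,Y)$ of varieties over $\Q$ along relative cycles produces the \emph{periods} of the Nori motive $H^i(X,Y)$. Kontsevich's algebra $P$ of formal periods \cite{Ko} retains only those relations between the integrals which come from geometry. His period conjecture says that the evaluation $P\to\C$ has no kernel. By a theorem of Nori, proved by Huber and M\"uller-Stach \cite{HM}, $P$ is the ring of functions on a torsor under the motivic Galois group. The conjecture thus asserts that a relation between periods remains true when the cycles are moved by this group. It can be studied one motive at a time, as in \cite{Hu}.

\begin{defn}\label{defconj}
The \emph{period conjecture holds for} a Nori motive $M$ over $\Q$ if evaluation is injective on the $\Q$-span of the formal periods of $M$. It holds \emph{in degree $\delta$} if it holds for $\bigoplus_{j\leq\delta}M^{\otimes j}$.
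\end{defn}

Huber and W\"ustholz \cite{HW} proved the conjecture for $1$-motives. Its analogue for period functions is a theorem of Ayoub \cite{Ay} and Nori. In this paper we pass from period functions to their values. For hypersurfaces the outcome is as follows. The de Rham--Betti group is recalled in Section \ref{sect1}; here it is taken over $\Q$.

\begin{thm}\label{thmpencil}
Let $X_t=\{f_0+tf_1=0\}\subset\Pe^{n+1}$ be a Lefschetz pencil over $\Q$ of degree at least $3$ with $n\geq1$, other than a pencil of cubic curves or cubic surfaces. Let $M_t$ be the primitive motive of $X_t$ and $b$ its rank. Fix $\varepsilon>0$ and $\delta\geq 1$. The following hold for all but finitely many reduced fractions $t=p/q$ with $|p|\leq q^{1-\varepsilon}$.
\begin{enumerate}
\item Assume that $X_0$ is smooth. Then the $b^2$ periods of $M_t$ are linearly independent over $\Q$. In particular the period conjecture holds for $M_t$. If $n$ is odd, it holds in degree $\delta$.
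\item With no assumption on $X_0$, the de Rham--Betti group and the motivic Galois group of $M_t$ have the same identity component. If $n$ is odd, every de Rham--Betti class on every power of $X_t$ is algebraic.
\end{enumerate}
\end{thm}

This applies for instance to quartic surfaces and quintic threefolds. Behind it is a statement about an arbitrary family of mixed motives over an open subset of $\A^1$, which may degenerate at $0$. Let $\Pi(t)$ be the period matrix, $N$ the connected algebraic monodromy group, and $U\subset N$ the connected local monodromy group at $0$. The group $U$ is trivial or of dimension one. We write $H(t)$ for the absolute height.

\begin{thm}[see Theorem \ref{main}]\label{thmintro}
Fix $d$, $\delta$ and $\varepsilon>0$. For all but finitely many algebraic numbers $t$ of degree at most $d$ with $|t|\leq H(t)^{-\varepsilon}$, and for all number fields $F\subset\C$ of degree at most $d$, the following holds. Let $Z$ be the set of $g\in N$ such that $\Pi(t)g$ satisfies all polynomial equations of degree at most $\delta$ over $F$ satisfied by $\Pi(t)$. Then $Z\cdot U$ is Zariski dense in $N$.
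\end{thm}

If the local monodromy is finite, this says that every relation is invariant under $N$. When the monodromy group is also connected, the period conjecture for all these fibres reduces to the conjecture for a single constant motive (Theorem \ref{reduction}). The factor $U$ cannot be omitted in general (Example \ref{exlog}).

The closest earlier result is due to Baldi, Binyamini and Urbanik \cite[Theorems 1.2 and 2.6]{BBU}. They exclude unexpected relations of bounded degree on an analytically dense set of algebraic fibres, and on a set of integers of density one in a Lefschetz pencil. We replace density one by finiteness of the exceptional set, and we allow all points of bounded degree with $|t|\leq H(t)^{-\varepsilon}$. For the de Rham--Betti conjecture, see Bost--Charles \cite{BC} and Kreutz--Shen--Vial \cite{KSV}, whose results go through abelian varieties.

Finiteness theorems of this shape are classical for $G$-functions (Galochkin, Bombieri \cite{Bo}, the Chudnovskys \cite{CC}, Andr\'e \cite{An1}). However, a period function is a linear combination of $G$-functions with unknown transcendental coefficients. We take from \cite{BBU} the idea of eliminating these coefficients by means of several exceptional fibres; see also \cite{DZ}. In \cite{BBU} the tuple of fibres has to lie on a fixed curve, which an arbitrary infinite exceptional set need not provide. What it does provide is a tuple with rapidly increasing heights, and we treat such tuples by the method of Roth \cite{Ro}. Two further ingredients are borrowed from the theory of $E$-functions: a relation is extended to a solution of the dual differential system, as in Beukers \cite{Beu}, and a weak rank inequality is amplified by symmetric powers, as in the work of Siegel and Shidlovskii.

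Section \ref{sect1} collects the known facts that we use. Section \ref{sect2} contains the main theorem, and Section \ref{sect3} combines it with the torsor structure of $P$. Appendix \ref{appA} gives a zero estimate. Appendix \ref{appB} applies it to values of $G$-functions. Neither appendix involves motives.

The full period conjecture remains open, and our results fall short of it in three ways. The exceptional set depends on $d$ and $\delta$, so no number is shown to be transcendental. As in Roth's theorem, the exceptional set is not determined effectively. Finally, if $U\neq1$ we only control the relations up to codimension one; in that case the density statement of \cite{BBU} is not superseded.

\section{Essentials of Periods in Families}\label{sect1}

The following conventions are in force throughout.
\begin{itemize}
\item Number fields are subfields of $\C$.
\item We write $h=\log H$ for the absolute logarithmic Weil height. The height of a finite family $(a_i)$ of algebraic numbers is that of the projective point $(1:a_1:a_2:\cdots)$. The height of a family of polynomials is that of its coefficients.
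\item \emph{Liouville's inequality} is the bound $|\log|a||\leq d\,h(a)$ for $a\neq0$ of degree at most $d$.
\item $\Sigma(d,\varepsilon)$ is the set of algebraic numbers $t\neq 0$ of degree at most $d$ with $|t|\leq H(t)^{-\varepsilon}$. By Northcott's theorem, a sequence of distinct elements of $\Sigma(d,\varepsilon)$ satisfies $h(t)\to\infty$ and $t\to0$.
\end{itemize}

\subsection*{$G$-systems}

\begin{defn}\label{defG}
\begin{enumerate}
\item A \emph{$G$-function} is a series $\sum a_jz^j$ over a number field which satisfies a linear differential equation over $\Qbar(z)$ and has the following property for some $c$. The conjugates of $a_0,\dots,a_j$, as well as a common denominator of these numbers, are bounded by $c^{j+1}$.
\item Let $f'=Af$ with $A\in M_n(\Qbar(z))$. Define matrices $A_j$ by $f^{(j)}/j!=A_jf$, and let $q$ be a polynomial such that $qA$ is polynomial. Then $q^jA_j$ is polynomial of degree $O(j)$. We speak of a \emph{$G$-system} if for some $c$ the conjugates and a common denominator of the coefficients of $q^iA_i$, $i\leq j$, are bounded by $c^{j+1}$.
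\end{enumerate}
\end{defn}

For a $G$-system and $t\in\Qbar$ with $q(t)\neq0$, the definition gives
\begin{equation}\label{jets}
h\bigl(A_0(t),\dots,A_j(t)\bigr)\leq c\,(j+1)(h(t)+1),
\end{equation}
where $c$ depends only on the system. We use the following standard results; see \cite[Chapters IV and V]{An1}, \cite{DGS} and \cite[\S3]{An2}.

\begin{prop}\label{Gfacts}
\begin{enumerate}
\item The class of $G$-systems is stable under subquotients, extensions, duals, tensor products and the substitutions $z\mapsto z^e$.
\item A $G$-system has a fundamental matrix $G(z)z^B$ at $0$, where $B\in M_n(\Q)$ is in Jordan form and the entries of $z^aG(z)$ are $G$-functions for some integer $a$.
\item The Gauss--Manin connection of a smooth projective family over an open subset of $\A^1_{\Qbar}$ is a $G$-system.
\end{enumerate}
\end{prop}

Let $\Pi(z)$ be any complex fundamental matrix of a $G$-system. Near $0$ we use the branch $-\pi<\arg z\leq\pi$. Continuation along a loop $\gamma$ replaces $\Pi$ by $\Pi\rho(\gamma)$. We denote by $N$ the identity component of the Zariski closure of the group of all $\rho(\gamma)$. We denote by $U\subset N$ the corresponding group for loops in a small punctured disc around $0$. By Proposition \ref{Gfacts}(2), $U$ is unipotent of dimension at most one.

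\subsection*{Motives}

Let $M$ be a Nori motive over $\Q$ with realisations $M_\dR$ and $M_B$. Its motivic Galois group $G_\mot(M)$ acts on $M_B^\vee$. For $\omega\in M_\dR$ and $\sigma\in M_B^\vee$ we have a formal period $(M,\omega,\sigma)\in P$ with value $\langle\omega,\sigma\rangle\in\C$. A choice of bases gives the period matrix $\Pi=(\langle\omega_j,\sigma_k\rangle)$.

\begin{lemma}\label{torsor}
The formal period $(M,\omega,\sigma)$ is zero if and only if $\langle\omega,g\sigma\rangle=0$ for all $g\in G_\mot(M)(\C)$.
\end{lemma}
\begin{proof}
By \cite[Sections 2 and 3]{HM}, $\Spec(P)$ is the torsor of tensor isomorphisms between the two realisations, and $(M,\omega,\sigma)$ is a matrix coefficient on it. Over $\C$, the period isomorphism identifies the torsor with the motivic Galois group, which is reduced. The matrix coefficient becomes $g\mapsto\langle\omega,g\sigma\rangle$.
\end{proof}

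If $M$ is defined over a number field $F$, consider the triple formed by the $F$-vector space $M_\dR$, the $\Q$-vector space $M_B$ and the period isomorphism. Its Tannaka group is the \emph{de Rham--Betti group} $G_\dRB(M/F)$, a $\Q$-subgroup of $G_\mot(M)$. The torsor comparing the two fibre functors is an $F$-subvariety of $\GL_n$ with complex points $\Pi\cdot G_\dRB(M/F)(\C)$. A \emph{de Rham--Betti class} is an element of $M_B\cap M_\dR$. The period conjecture predicts $G_\dRB=G_\mot$; see \cite[7.5]{An3}, \cite{BC} and \cite{KSV}.

By a \emph{family of motives} we mean $M_t=H^i(X_t,Y_t)$, where $X$ is a variety over a dense open subset $S\subset\A^1_\Q$ and $Y\subset X$ is closed. We shrink $S$ freely. We may then assume that the Betti realisations form a local system, and that the de Rham realisations are the fibres of a trivial bundle with connection over $\Q$. The weight filtration exhibits the connection as an iterated extension of subquotients of those in Proposition \ref{Gfacts}(3). Hence the period matrix $\Pi(z)$ is a fundamental matrix of a $G$-system.

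In this case $N$ is defined over $\Q$. It has no non-trivial characters over $\C$, because its image on the graded pieces of the weight filtration is semisimple \cite[4.2.9]{De1} and the kernel is unipotent.

We also need the theorem of the fixed part for Nori motives; see \cite{Ar}, \cite{Ja} and \cite[\S2.3]{JT}.

\begin{prop}\label{fixedpart}
Let $T_t$ be obtained from a family of motives by direct sums, tensor products and exterior powers. After shrinking $S$, there is a motive $C$ over $\Q$ with epimorphisms $T_t\to C$ for $t\in S(\Q)$ which identify $C_B^\vee$ with the monodromy invariants in $(T_t)_B^\vee$.
\end{prop}

We call $C$ the \emph{constant part} of $T$.

\section{Main Theorem}\label{sect2}

Geometry plays no role in this section. We fix a $G$-system of rank $n$ and an arbitrary complex fundamental matrix $\Pi$. Algebraic groups are identified with their complex points.

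\begin{defn}
Let $t\neq0$ be small, $F$ a number field and $\delta\geq1$. A \emph{relation} at $t$ is a polynomial over $F$ of degree at most $\delta$ in the entries of an $n\times n$ matrix which vanishes at $\Pi(t)$. We put
\[
Z(t,F,\delta)=\{g\in N\mid \text{all relations at $t$ vanish at $\Pi(t)g$}\}.
\]
\end{defn}

\begin{thm}\label{main}
Fix $d,\delta\geq1$ and $\varepsilon>0$. There is a finite subset of $\Sigma(d,\varepsilon)$ such that for every $t\in\Sigma(d,\varepsilon)$ outside it and every $F$ of degree at most $d$, the set $Z(t,F,\delta)\cdot U$ is Zariski dense in $N$.

In particular $Z(t,F,\delta)$ has codimension at most one, and it equals $N$ if the local monodromy at $0$ is finite.
\end{thm}

We begin with a normalisation. The substitution $z\mapsto z^e$ does not change $N$ or $U$, and it replaces $t$ by $t^{1/e}\in\Sigma(de,\varepsilon)$. Enlarging $F$ can only make $Z$ smaller, so after increasing $d$ we may assume $t\in F$. Multiplying $\Pi$ by a power of $z$ then has no effect on $Z$. By Proposition \ref{Gfacts}(2) we may therefore assume
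\[
\Pi(z)=G(z)z^B\Pi_0,
\]
with $G$ a matrix of $G$-functions, $B\in M_n(\Q)$ nilpotent and $\Pi_0\in\GL_n(\C)$. We know nothing about the entries of $\Pi_0$. The group $U$ consists of the matrices $u(\lambda)=\Pi_0^{-1}e^{\lambda B}\Pi_0$ for $\lambda\in\C$. Put
\[
\Psi(z)=G(z)\Pi_0=\Pi(z)u(-\log z).
\]

The matrix $G$ solves the system $G'=AG-GB/z$ of rank $n^2$. This is a $G$-system, being the tensor product of the given one with an iterated extension of trivial systems.

\begin{lemma}\label{Nzero}
There is a connected closed subgroup $N_0\subset N$ with $N=N_0U$ and the following property. For small $t\neq0$ and $g\in N_0$, some translate of the solution $G$ under the connected monodromy group of $G'=AG-GB/z$ takes the value $\Psi(t)g\Pi_0^{-1}$ at $t$.
\end{lemma}
\begin{proof}
Let $w(\gamma)$ be the winding number of a loop around $0$. Let $\tilde N\subset N\times\C$ be the identity component of the Zariski closure of the pairs $(\rho(\gamma),2\pi i\,w(\gamma))$. It surjects onto $N$ and contains all $(u(\lambda),\lambda)$. Put $N_0=\{g\mid (g,0)\in\tilde N\}$. This group is normalised by $U$. It is the image of $\tilde N$ under $(g,\lambda)\mapsto gu(-\lambda)$. Hence it is connected and $N=N_0U$.

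The solutions of the system are the matrices $\Pi(z)Wz^{-B}$ with $W$ constant. Its connected monodromy group is the image of $\tilde N$ acting by $W\mapsto gWe^{-\lambda B}$. The solution $G$ belongs to $W=\Pi_0^{-1}$. Its translate by $(g,0)$ has the value
\[
\Pi(t)g\Pi_0^{-1}t^{-B}=\Psi(t)\,u(\log t)\,g\,u(-\log t)\,\Pi_0^{-1}
\]
at $t$. As $g$ runs through $N_0$, so does $u(\log t)gu(-\log t)$.
\end{proof}

The next proposition eliminates $\Pi_0$. The polynomial in it has arbitrary complex coefficients, and there is no condition on the heights of the $x_i$.

\begin{prop}\label{sequences}
Let $V$ be a finite dimensional $\Q$-vector space with a right action of $\GL_n$ given by polynomials over $\Q$. Let $t_1,t_2,\dots$ be distinct small elements of $\Sigma(d,\varepsilon)$, and let $x_i\in V\otimes F_i$ with $[F_i:\Q]\leq d$. Put $y_i=x_i\cdot\Psi(t_i)\in V_\C$.

If a polynomial $Q$ on $V_\C$ vanishes at all $y_i$, then it vanishes on $y_i\cdot N_0$ for all large $i$.
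\end{prop}
\begin{proof}
Replacing $V$ by $\bigoplus_{j\leq\deg Q}V^{\otimes j}$ and $x_i$ by $(x_i^{\otimes j})_j$, we may assume that $Q$ is a linear form. The spans of the tails $\{y_i\mid i\geq i_0\}$ decrease with $i_0$. After dropping finitely many terms they are all equal to one subspace $W\subset\ker Q$, of dimension $m-1$, say. We show that $y_i\cdot N_0\subset W$ for large $i$.

Let $k$ bound the degrees of the polynomials defining the action. Let $f$ be the vector of all entries of $G^{\otimes j}$ for $0\leq j\leq k$. It consists of $G$-functions and solves a $G$-system. Let $C$ be the constant of Theorem \ref{separated} for $f$, $m$, $\varepsilon$ and the degree bound $d^{2m}$.

Every tail spans $W$, and $h(t_i)\to\infty$. So we can choose $i_1,\dots,i_{m-1}$ one after the other such that the $y_{i_l}$ form a basis of $W$ and
\[
h(t_{i_1})\geq C,\qquad h(t_{i_{l+1}})\geq C\,h(t_{i_l}).
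\]
These inequalities remain true if we append any large index $i_m=i$. We have $y_{i_1}\wedge\dots\wedge y_{i_m}=0$. Applying $\Pi_0^{-1}$ gives
\[
x_{i_1}\cdot G(t_{i_1})\wedge\dots\wedge x_{i_m}\cdot G(t_{i_m})=0 .
\]
Each coordinate of the left hand side is a multilinear form in $f(t_{i_1}),\dots,f(t_{i_m})$. Its coefficients and the points $t_{i_l}$ lie in a field of degree at most $d^{2m}$. By Theorem \ref{separated} and Lemma \ref{Nzero}, the equation remains true when $G(t_i)$ in the last factor is replaced by $\Psi(t_i)g\Pi_0^{-1}$ with $g\in N_0$. Applying $\Pi_0$, we get
\[
y_{i_1}\wedge\dots\wedge y_{i_{m-1}}\wedge y_i\cdot g=0 .
\]
This means $y_i\cdot g\in W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the conclusion fails for pairs $(t_i,F_i)$, $i\geq1$, with distinct $t_i$. Let $V_0$ be the space of polynomials over $\Q$ of degree at most $\delta$ on $n\times n$ matrices, with the right action $(L\cdot g)(W)=L(gW)$. Put $V=V_0^{\oplus\dim V_0}$. Choose $x_i\in V\otimes F_i$ whose components span the space of relations at $t_i$, and put $y_i=x_i\cdot\Psi(t_i)$. Then $y_i(u(\log t_i))=x_i(\Pi(t_i))=0$. Hence all $y_i$ lie in the constructible set
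\[
\mathcal C=\{y\in V_\C\mid y(u)=0\text{ for some }u\in U\}.
\]

Pass to a subsequence whose Zariski closure $\Yh\subset V_\C$ is minimal among the closures of infinite subsequences. A proper closed subset of $\Yh$ then contains $y_i$ for only finitely many $i$. The dense constructible subset $\mathcal C\cap\Yh$ contains a dense open subset $\Yh^\circ$ of $\Yh$, and so $y_i\in\Yh^\circ$ for large $i$. Proposition \ref{sequences}, applied to generators of the ideal of $\Yh$, shows that $y_i\cdot N_0\subset\Yh$ for large $i$.

Fix such an $i$. The set $N_0^\circ=\{g\in N_0\mid y_i\cdot g\in\Yh^\circ\}$ is open and contains $1$, so it is dense in $N_0$. For $g\in N_0^\circ$ there is $u\in U$ with
\[
0=x_i\bigl(\Psi(t_i)gu\bigr)=x_i\bigl(\Pi(t_i)\,u(-\log t_i)\,g\,u\bigr).
\]
Therefore $Z(t_i,F_i,\delta)\cdot U$ contains $u(-\log t_i)N_0^\circ U$. This set is dense in $N=N_0U$, a contradiction.
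\end{proof}

\begin{ex}\label{exlog}
The motive $H^1(\G_m,\{1,2,t\})$ has the periods $\log2$ and $\log t$. At $t=2^{-j}$ they satisfy $\log t+j\log2=0$. This relation is not invariant under $N=U$. So the factor $U$ in Theorem \ref{main} is needed.
\end{ex}

\section{Consequences for the Period Torsor}\label{sect3}

We now apply Theorem \ref{main} to the period matrix of a family of motives $M_t$.

\subsection*{The period conjecture}

\begin{cor}\label{linear}
Assume that the local monodromy at $0$ is finite and that $N$ acts absolutely irreducibly. For all but finitely many $t\in\Sigma(d,\varepsilon)$, the entries of $\Pi(t)$ are linearly independent over every number field of degree at most $d$. In particular the period conjecture holds for $M_t$ when such a $t$ is rational.
\end{cor}
\begin{proof}
By Theorem \ref{main}, a linear form which vanishes at $\Pi(t)$ vanishes on $\Pi(t)N$. By Burnside's theorem this set spans all matrices.
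\end{proof}

In general a family may contain any given motive as a constant summand, so some hypothesis is unavoidable. Constant parts turn out to be the only obstruction.

\begin{thm}\label{reduction}
Assume that the local monodromy at $0$ is finite and that the Zariski closure of the monodromy group is connected. For every $\delta$ there is a tensor construction on $M$ whose constant part $C$ has the following property. If the period conjecture holds for $C$, then for every $\varepsilon>0$ it holds in degree $\delta$ for $M_t$ for all but finitely many $t\in\Sigma(1,\varepsilon)$.
\end{thm}
\begin{proof}
Let $r$ be the rank of $M'=\bigoplus_{j\leq\delta}M^{\otimes j}$ and put $E=(M')^{\oplus r}$. Let $C$ be the constant part of the exterior algebra $\bigwedge E$. Take $t$ outside the finite set given by Theorem \ref{main}.

Every $\Q$-linear combination of formal periods of $M'_t$ is a single symbol $(E_t,\omega,\sigma)$. Suppose that $\langle\omega,\sigma\rangle=0$ and $\sigma\neq0$. This is a relation of degree at most $\delta$ at $t$. Hence $\omega$ annihilates the subrepresentation $W\subset(E_t)_B^\vee$ of $N$ generated by $\sigma$.

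Let $a=\dim W$ and let $w$ generate $\bigwedge^aW$. The monodromy preserves a lattice, so it acts on $w$ by signs. By connectedness it fixes $w$, that is, $w\in C_B^\vee$. For all $\eta\in\bigwedge^{a-1}(E_t)_\dR$ we have $\langle\omega\wedge\eta,w\rangle=0$. These numbers are periods of $C$. By hypothesis the corresponding formal periods vanish. Lemma \ref{torsor} gives
\[
\langle\omega\wedge\eta,gw\rangle=0\qquad\text{for all $\eta$ and all }g\in G_\mot(E_t)(\C).
\]
This says that $\omega$ annihilates $gW$, which contains $g\sigma$. Applying Lemma \ref{torsor} again, we get $(E_t,\omega,\sigma)=0$.
\end{proof}

\subsection*{The de Rham--Betti group}

For this group we obtain a statement about all tensor powers at once, and we can allow infinite local monodromy. We use the following theorem of Hrushovski \cite[\S3]{Hr}; see also \cite{Fe}.

\begin{prop}\label{envelope}
For every $n$ there is $\delta_0$ with the following property. Every algebraic subgroup $H\subset\GL_n(\C)$ is contained in an algebraic subgroup $\tilde H$ such that
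\begin{enumerate}
\item $\tilde H$ is the zero set in $\GL_n(\C)$ of polynomials of degree at most $\delta_0$;
\item $H$ contains the common kernel of the characters of the identity component of $\tilde H$.
\end{enumerate}
\end{prop}

\begin{thm}\label{dRB}
Assume that the local monodromy at $0$ is finite, or that $N$ has no $\Q$-subgroup of codimension one. For all but finitely many $t\in\Sigma(d,\varepsilon)$, and all number fields $F\ni t$ of degree at most $d$, we have
\[
N\subset G_\dRB(M_t/F).
\]
In particular, every de Rham--Betti class in every tensor construction on $M_t$ is invariant under $N$.
\end{thm}
\begin{proof}
Apply Theorem \ref{main} with $\delta=\delta_0$, and put $H=G_\dRB(M_t/F)$. Let $I$ be the space of complex polynomials of degree at most $\delta_0$ vanishing on $H$, and let $H'\subset\GL_n$ be its zero set. The space $I$ is defined over $\Q$ and stable under left translation by $H$. It follows that $H'$ is the stabiliser of $I$ under right translation. Hence $H'$ is a $\Q$-subgroup. By Proposition \ref{envelope}(1) we have $H'\subset\tilde H$.

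The torsor $\Pi(t)H$ is defined over $F$. So the polynomials of degree at most $\delta_0$ vanishing on it are spanned by polynomials over $F$, and these are relations at $t$. This shows $Z(t,F,\delta_0)\subset H'\cap N$. Thus $H'\cap N$ has codimension at most $\dim U$ in $N$. Either hypothesis now gives $N\subset H'\subset\tilde H$. Since $N$ is connected and has no non-trivial characters, Proposition \ref{envelope}(2) gives $N\subset H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmpencil}]
We have $M_t\cong H^{n+1}(\Pe^{n+1},X_t)$, so this is a family of motives. The non-zero fractions in the statement lie in $\Sigma(1,\varepsilon)$. By \cite[4.4]{De2} and \cite{Bea}, $N=\Sp_b$ for odd $n$ and $N=\SO_b$ for even $n$. Moreover $b\geq6$. The cup product gives
\[
\Pi(t)\,J\,{}^t\Pi(t)=(2\pi i)^nJ_t
\]
with invertible rational matrices $J$ and $J_t$. The group $G_\mot(M_t)$ is contained in the similitude group of $J$, whose identity component is $\G_m\cdot N$.

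(1) If $X_0$ is smooth, there is no local monodromy, and Corollary \ref{linear} gives the linear independence. Let $n$ be odd. By Theorem \ref{main}, a relation over $\Q$ of degree at most $\delta$ vanishes on
\[
\Pi(t)N=\{W\mid WJ\,{}^tW=(2\pi i)^nJ_t\}.
\]
As $\pi$ is transcendental, automorphisms of $\C$ allow us to replace $(2\pi i)^n$ by any transcendental number. Hence the relation vanishes on $\Pi(t)\GSp_b$. By Lemma \ref{torsor} it holds in $P$.

(2) The group $N$ is almost simple of rank at least two, so it has no subgroup of codimension one. Theorem \ref{dRB} gives $N\subset G_\dRB(M_t/\Q)$. The similitude character has infinite image on this group, again because $\pi$ is transcendental. So both $G_\dRB(M_t/\Q)$ and $G_\mot(M_t)$ have identity component $\G_m\cdot N$.

Let $n$ be odd. The cohomology of $X_t$ is the sum of $M_t$ and of Tate motives. The derived group of $G_\dRB(M_t\oplus\Q(1)/\Q)$ is $\Sp_b$, acting trivially on $\Q(1)$. It fixes every de Rham--Betti class in $H^{2j}(X_t^k)(j)$. By the first fundamental theorem of invariant theory, such a class is a polynomial in hyperplane classes and classes of partial diagonals.
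\end{proof}

\begin{ex}
Consider the motive of rank four in the cohomology of the Dwork quintic $\sum x_i^5=5\psi\prod x_i$. It is $H^3$ of the quotient by the usual group of diagonal symmetries. Here $N=\Sp_4$ by \cite{BH}, and the monodromy at $\psi=\infty$ is maximally unipotent. Theorem \ref{dRB} applies with $t=1/\psi$. As above, the de Rham--Betti group over $\Q$ is $\GSp_4$ for all but finitely many integers $\psi$.
\end{ex}

\appendix
\section{Wronskians}\label{appA}

This appendix extends Roth's lemma from polynomials to solutions of differential systems.

Let $F$ be a number field and $z=(z_1,\dots,z_m)$. Let $t\in F^m$ be a point with heights $h_i=h(t_i)>0$. We write $\Oh$ for the local ring of $F[z]$ at $t$. For a multi-index $j$ put $w(j)=\sum j_ih_i$. For a non-zero series $\Phi\in\C[[z-t]]$, let $v(\Phi)$ be the least $w(j)$ such that $(z-t)^j$ occurs in $\Phi$. This is a valuation.

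A finitely generated $\Oh$-module with an integrable connection is free \cite[Proposition 8.8]{Ka}. Let $\Vh\subset F[[z-t]]$ be a finitely generated $\Oh$-submodule which is stable under the partial derivatives. We fix a basis $\phi_1,\dots,\phi_r$ of $\Vh$.

\begin{lemma}\label{wronskian}
Let $0\neq\Phi\in\Vh$. There are partial derivatives $\Phi_1,\dots,\Phi_s$ of $\Phi$ of order less than $r$, with $1\leq s\leq r$, such that the matrix $M$ defined by $\Phi_l=\sum_aM_{la}\phi_a$ has a non-zero $s\times s$ minor $W$ satisfying
\[
v(W)\geq v(\Phi)-r\max_ih_i .
\]
\end{lemma}
\begin{proof}
Let $\Vh'\subset\Vh$ be the submodule generated by all derivatives of $\Phi$. It is free, with basis $\psi_1,\dots,\psi_s$, say. Some derivative of $\Phi$ is non-zero at $t$, so we may assume $\psi_1(t)\neq0$.

The $F(z)$-span of the derivatives of order at most $k$ grows strictly with $k$ until it has dimension $s$. So there are independent derivatives $\Phi_1,\dots,\Phi_s$ of order less than $r$. Write $\Phi_l=\sum_kM'_{lk}\psi_k$. By Cramer's rule $\det(M')\psi_1\in\sum_l\Oh\,\Phi_l$. Therefore
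\[
v(\det M')\geq\min_lv(\Phi_l)\geq v(\Phi)-r\max_ih_i .
\]
We have $M=M'M''$, where $M''$ expresses the $\psi_k$ in the $\phi_a$. Hence every $s\times s$ minor of $M$ is a multiple of $\det M'$ in $\Oh$. One of these minors is non-zero.
\end{proof}

We quote Roth's lemma from \cite[Lemma 6.3.7]{BG}.

\begin{lemma}[Roth]\label{roth}
Let $0\neq W\in\Qbar[z]$ have degree at most $d_i$ in $z_i$, where $d_i\geq1$. Let $0<\sigma\leq1/2$. Assume that $d_{i+1}\leq\sigma d_i$ for $i<m$ and that
\[
h(W)+4md_1\leq\sigma\min_id_ih_i .
\]
Then some $(z-t)^j$ with $\sum j_i/d_i\leq2m\sigma^{1/2^{m-1}}$ occurs in $W$.
\end{lemma}

\begin{defn}
For $C\geq1$, the point $t$ is \emph{$C$-separated} if $h_1\geq C$ and $h_{i+1}\geq Ch_i$ for $i<m$.
\end{defn}

\begin{prop}\label{zeroestimate}
Given $m$, $r_0$, $c>0$ and $\theta>0$, there is a constant $C$ with the following property. Assume that $t$ is $C$-separated and $r\leq r_0$. Let $X$ be sufficiently large in terms of all these data, including $t$ and the $\phi_a$. Let $P_1,\dots,P_r\in F[z]$ be not all zero, with
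\[
\deg_{z_i}P_a\leq X/h_i,\qquad h(P_1,\dots,P_r)\leq cX/h_1 .
\]
Then $v(\sum_aP_a\phi_a)\leq\theta X$.
\end{prop}
\begin{proof}
Apply Lemma \ref{wronskian} to $\Phi=\sum P_a\phi_a$. Choose $q\in F[z]$ with $q(t)\neq0$ which clears the denominators of the matrices expressing the first derivatives of the $\phi_a$ in the basis. The entries of $q^rM$ are obtained from the $P_a$ by differential operators with polynomial coefficients. These operators belong to a finite list independent of $X$. So $W_1=q^{rs}W$ is a non-zero polynomial, and as $X\to\infty$
\begin{gather*}
\deg_{z_i}W_1\leq r_0X/h_i+O(1),\qquad h(W_1)\leq r_0cX/h_1+O(\log X),\\
v(W_1)\geq v(\Phi)-O(1).
\end{gather*}

Put $d_i=\lfloor2r_0X/h_i\rfloor$ and $\sigma=(c+8m+1)/C$. Take $C$ so large that $\sigma\leq1/2$. For large $X$ we have $\deg_{z_i}W_1\leq d_i$ and $d_{i+1}\leq\sigma d_i$. We also have
\[
h(W_1)+4md_1\leq\sigma r_0X\leq\sigma\min_id_ih_i .
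\]
Since $w(j)\leq2r_0X\sum j_i/d_i$, Lemma \ref{roth} gives
\[
v(W_1)\leq4mr_0\,\sigma^{1/2^{m-1}}X .
\]
It suffices to choose $C$ so that the coefficient of $X$ is at most $\theta/2$.
\end{proof}

\section{$G$-functions at separated points}\label{appB}

Let $f$ be a solution of a $G$-system of rank $n$ whose entries are $G$-functions. If $t$ is an ordinary point, we write $\Gamma_t$ for the connected algebraic monodromy group acting on the germs of solutions at $t$.

\begin{thm}\label{separated}
Given $m,d\geq1$ and $\varepsilon>0$, there is a constant $C$ with the following property. Let $F$ be a number field of degree at most $d$. Let $t\in F^m$ be $C$-separated with $|t_i|\leq H(t_i)^{-\varepsilon}$ for all $i$. Let $L$ be an $m$-linear form over $F$ such that
\[
L\bigl(f(t_1),\dots,f(t_m)\bigr)=0 .
\]
Then $L\bigl((g_1f)(t_1),\dots,(g_mf)(t_m)\bigr)=0$ for all $g_i\in\Gamma_{t_i}$.
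\end{thm}

The constant does not depend on $L$. For $m=1$ this is a form of Bombieri's theorem \cite{Bo}.

We first set up the proof. Let $K$ be a number field over which $f$ and the system are defined. Increasing $d$, we may assume $K\subset F$. We may also assume $L\neq0$. We take $C$ so large that the $t_i$ are ordinary points in the disc of convergence of $f$. Put
\[
\mathbf f(z)=f(z_1)\otimes\dots\otimes f(z_m).
\]
This vector has $\nu=n^m$ entries $\mathbf f_a$, and it solves the external product of $m$ copies of the system. Let $\ell=(\ell_a)$ be the solution of the dual system near $t$ with $\ell(t)=L$. Its entries lie in $F[[z-t]]$. The pairing of $\ell$ and $\mathbf f$ is constant, so the hypothesis becomes an identity of functions:
\begin{equation}\label{identity}
\sum_a\ell_a\mathbf f_a=0 .
\end{equation}

Let $\Mh$ be the field of meromorphic germs at $t$ and put $\Fh=F(z,\mathbf f)\subset\Mh$. Let $V_k\subset\Mh$ be the $F(z)$-span of the monomials of degree $k$ in the $\ell_a$. Finally put
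\[
\kappa=\lceil2(dm+1)/\varepsilon\rceil,\qquad\eta=1/(2\kappa^m).
\]
It is essential in the next proposition that $\eta$ is independent of $k$.

\begin{prop}\label{rank}
Let $k,e\geq1$ and assume that $C$ is large in terms of $f$, the system, $m$, $d$, $\varepsilon$, $k$ and $e$. Let $\Kh$ be an $\Fh$-subspace of the kernel of the multiplication map $V_k\otimes_{F(z)}\Fh\to\Mh$. Assume that $\Kh$ is spanned by tensors $\sum\phi\otimes\lambda$ in which the $\lambda$ are monomials of degree at most $e$ in the $\mathbf f_a$. Then
\[
\operatorname{codim}\Kh\geq\eta\dim V_k .
\]
\end{prop}
\begin{proof}
We use the notation of Appendix \ref{appA}. The constants $c_1,c_2,\ldots\geq1$ depend only on $f$, the system, $m$, $d$, $\varepsilon$, $k$ and $e$. They do not depend on $C$, $F$, $t$, $L$ or $\Kh$. The parameter $X$ is chosen last. Terms which are $o(X)$ may depend on all the other data; they are absorbed into $X/h_1$.

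The vector $\ell^{\otimes k}$ solves the external product of $m$ copies of a fixed $G$-system, namely the $k$-th tensor power of the dual system. So its entries generate an $\Oh$-module $\Vh$ which is stable under derivatives. By Nakayama's lemma some of these entries form a basis $\phi_1,\dots,\phi_r$. Here $r=\dim V_k\leq\nu^k$. By \eqref{jets}, the Taylor coefficients of the $\phi_a$ at $t$ of multi-index at most $j$ form a family of height at most
\begin{equation}\label{phijets}
c_1w(j)+O(1).
\end{equation}

Suppose that $s=\operatorname{codim}\Kh<\eta r$. After renumbering the $\phi_a$, Cramer's rule gives
\[
\Delta\phi_a=\sum_{l=1}^sg_{al}\phi_l\qquad(1\leq a\leq r),
\]
where $\Delta\neq0$ and the $g_{al}$ lie in $F[z,\mathbf f]$ and have degree at most $e\nu^k$ in $\mathbf f$. So each $g_{al}$ is an $F[z]$-linear combination of products of $G$-functions in the separate variables $z_i$. These $G$-functions are taken from a finite list which does not depend on $t$ or $L$.

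\emph{The auxiliary function.} Put $D_i=\lceil X/h_i\rceil$. We look for $P_1,\dots,P_r\in F[z]$ of degree less than $D_i$ in $z_i$ such that none of the series
\[
\Theta_l=\sum_aP_ag_{al}\in F[[z]]\qquad(1\leq l\leq s)
\]
contains a monomial $z^j$ with $j_i<\kappa D_i$ for all $i$. There are $r\prod D_i$ unknowns and $s\kappa^m\prod D_i$ equations, which is less than half as many. The coefficients of the equations have conjugates and a common denominator bounded by $\exp(c_2X/h_1)$. Siegel's lemma over $F$ gives a non-zero solution in algebraic integers whose conjugates are bounded by $\exp(c_3X/h_1)$. Put
\[
\Phi=\sum_aP_a\phi_a\neq0,\qquad\text{so that}\qquad\Delta\Phi=\sum_l\Theta_l\phi_l .
\]

Let $0<\theta\leq1$ be a constant to be fixed below. By Proposition \ref{zeroestimate}, if $C$ is large in terms of $\theta$, then
\begin{equation}\label{smallindex}
v(\Phi)\leq\theta X,\qquad X/h_1\leq\theta X .
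\end{equation}
Order the monomials $(z-t)^j$ first by $w(j)$ and then lexicographically. The first non-zero coefficient of a series is multiplicative. Let $\alpha\in F$ be the first non-zero coefficient of $\Phi$.

\emph{The size of $\alpha$.} The coefficient of $z^j$ in $\Theta_l$ is bounded by $\exp(c_4X/h_1)\,c_4^{|j|}$. For large $C$ we have
\[
2c_4|t_i|\leq\exp(-\varepsilon h_i/2)\leq1/2 .
\]
Every monomial of $\Theta_l$ has $j_i\geq\kappa D_i$ for some $i$. Summing geometric series, we get
\[
|\Theta_l(z)|\leq\exp(-\varepsilon\kappa X/2+c_5X/h_1)\qquad\text{for }|z_i|\leq2|t_i| .
\]
Now apply Cauchy's estimate on the polydisc $|z_i-t_i|\leq|t_i|$, and use $|t_i|^{-1}\leq\exp(dh_i)$. The coefficient of $(z-t)^j$ in $\Theta_l$ is at most $\exp(d\,w(j))$ times the bound just displayed. By \eqref{phijets}, the coefficient of $(z-t)^j$ in $\phi_l$ is at most $\exp(dc_1w(j)+O(1))$. The first non-zero term of $\Delta$ does not depend on $X$. Comparing first terms in $\Delta\Phi=\sum\Theta_l\phi_l$ yields
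\[
\log|\alpha|\leq-\varepsilon\kappa X/2+c_6\bigl(v(\Phi)+X/h_1\bigr).
\]

\emph{The height of $\alpha$.} The Taylor coefficients of the $P_a$ at $t$ form a family of height at most
\[
c_3X/h_1+\sum_i(X/h_i)(h_i+\log2)+o(X).
\]
Together with \eqref{phijets} this gives
\[
h(\alpha)\leq mX+c_7\bigl(v(\Phi)+X/h_1\bigr).
\]

Liouville's inequality, the choice of $\kappa$ and \eqref{smallindex} now imply
\[
X\leq(\varepsilon\kappa/2-dm)X\leq2(c_6+dc_7)\,\theta X .
\]
The constants $c_6$ and $c_7$ do not depend on $\theta$. Taking $\theta=1/(3(c_6+dc_7))$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{separated}]
Let $E_0$ be the algebraic closure of $K(z)$ in $K(z,\mathbf f)$. It is finite over $K(z)$. Hence there are $e\geq1$ and $0\neq\beta\in K[z,\mathbf f]$ such that $\beta E_0$ lies in the $K(z)$-span of the monomials of degree at most $e$ in $\mathbf f$. These data do not depend on $F$, $t$ or $L$. Put $E=FE_0$. The extension $K(z,\mathbf f)/E_0$ is regular, and therefore so is $\Fh/E$.

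Choose $k_0$ with
\begin{equation}\label{kzero}
(1-\eta)^{-k_0}>\binom{k_0+\nu-1}{\nu-1},
\end{equation}
and take $C$ so large that Proposition \ref{rank} applies to $e$ and all $k\leq k_0$.

Consider the graded ring
\[
\Rh=\bigoplus_{k\geq0}EV_k\,T^k\subset\Mh[T],
\]
and put $r_k=\dim_E\Rh_k$. As $\Rh$ is a domain and $\Fh/E$ is regular, $\Rh\otimes_E\Fh$ is a domain. We claim that its element
\[
R=\sum_a\ell_aT\otimes\mathbf f_a
\]
is zero.

Suppose not. Then the target of the surjection
\[
V_k\otimes_{F(z)}\Fh\longrightarrow(\Rh_k\otimes_E\Fh)\big/R\cdot(\Rh_{k-1}\otimes_E\Fh)
\]
has dimension $r_k-r_{k-1}$. Its kernel $\Kh$ is spanned by two kinds of tensors. The first are $\beta$ times the elements of the kernel of $V_k\otimes_{F(z)}E\to EV_k$. The second are the tensors $\sum_a\phi\ell_a\otimes\mathbf f_a$ with $\phi\in V_{k-1}$. Both kinds map to zero in $\Mh$, the second by \eqref{identity}. So Proposition \ref{rank} gives
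\[
r_k-r_{k-1}\geq\eta\dim V_k\geq\eta\,r_k\qquad(1\leq k\leq k_0).
\]
As $r_0=1$, we get $r_{k_0}\geq(1-\eta)^{-k_0}$. By \eqref{kzero} this exceeds the number of monomials of degree $k_0$ in the $\ell_a$. The contradiction proves the claim.

Let $(\ell_l)_{l\in J}$ be an $E$-basis of $EV_1$, and write $\ell_a=\sum_{l\in J}e_{al}\ell_l$ with $e_{al}\in E$. The claim says that
\begin{equation}\label{algrel}
\sum_ae_{al}\,\mathbf f_a=0\qquad(l\in J).
\end{equation}
The $e_{al}$ are algebraic functions of $z$. Let $S\subset\C$ be the set of ordinary points of the system. Choose a Zariski dense open subset $\Omega\subset S^m$ over which all branches of the $e_{al}$ are holomorphic and unramified, with a base point close to $t$. A subgroup of finite index in $\pi_1(\Omega)$ fixes the $e_{al}$. For $\gamma$ in this subgroup, continuing \eqref{algrel} gives $\sum_ae_{al}(\gamma\mathbf f)_a=0$ for all $l\in J$. Hence
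\[
\sum_a\ell_a\,(\gamma\mathbf f)_a=0 .
\]
The map $\pi_1(\Omega)\to\pi_1(S)^m$ is surjective. So the Zariski closure of the image of our subgroup contains $\Gamma_{t_1}\times\dots\times\Gamma_{t_m}$, and the last identity holds for all elements of this product. Evaluating it at $t$ proves the theorem.
\end{proof}

\end{document}
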